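\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,tikz,cite}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bits}{\{0,1\}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\RO}{\mathsf{RO}}
\newcommand{\IC}{\mathsf{IC}}
\newcommand{\LF}{\mathsf{LF}}
\newcommand{\Sim}{\mathsf{Sim}}
\newcommand{\Tok}{\mathsf{Tok}}
\newcommand{\lst}{\mathsf{list}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\Fill}{\mathsf{Fill}}

\begin{document}

\title{Ideal Ciphers from Random Oracles, Quantumly}
\author{Claude}
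\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A composition theorem moves security proofs from one model to another, provided the resources of the first can be built from those of the second. The best-known classical instance is the equivalence of the random oracle model and the ideal cipher model. Whether it survives when adversaries query in superposition has been open. We prove a quantum equivalence, in three parts.

First, we build an ideal cipher of any key and block length from a random oracle. For all $q$ and $\varepsilon$, a quantum simulator of size polynomial in $q$ and $1/\varepsilon$ fools every $q$-query distinguisher up to error $\varepsilon+2^{-\lambda}$, where $\lambda$ is the security parameter. The bound has no birthday term.

Second, we obtain translations between the two models in both directions. They preserve the security of single-stage games in the usual asymptotic sense, and composable security up to any inverse-polynomial error.

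Finally, the proof shows that a random oracle yields a random function whose preimages can be listed, with exponentially small simulation error.

For the cipher, we do not obtain a single polynomial-time simulator with negligible error.
\end{abstract}

\section{Introduction}

Composable security promises that proofs can be moved, both into larger protocols and into other models. Farshim, Karvonen, Knispel, Kohlweiss and Wadler~\cite{FKKKW26} give a categorical account of Universal Composability (UC)~\cite{Can20} in which composition is proved once for all models of computation, quantum computation included. Their long-term aim is a system of security-preserving translations. For models that differ in their idealized resources, a composition theorem supplies half of such a translation. The other half is an emulation of the resources of one model by those of the other.

The classical prototype is the equivalence of the random oracle model and the ideal cipher model~\cite{CDMP05,CHK16,DS16}. Does it hold in the quantum world? Unruh's lifting theorem~\cite{Unr10} does not answer this. It concerns classical functionalities, which measure their inputs, whereas a quantum attacker can evaluate a hash function or a cipher in superposition~\cite{BDF11}. Classical UC proofs can fail under such queries even for natural protocols~\cite{BJ26}. Ideal ciphers are known to give quantum random oracles~\cite{Zha21}, but no construction was known in the other direction (see, e.g.,~\cite[Section~3.4.3]{BJ26}). This paper gives one.

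\begin{theorem}[Ideal ciphers from random oracles]\label{thm:main}
For all $k\ge0$ and $n,\lambda\ge1$ there is a deterministic classical algorithm $C$, running in time $\poly(k,n,\lambda)$ with access to a random oracle $H$, with the following property. For all $q\ge1$ and $\varepsilon\in(0,1)$ there is a stateful quantum simulator $\Sim$ of size $\poly(k,n,\lambda,q,1/\varepsilon)$ such that every distinguisher $\mathcal D$ making at most $q$ quantum queries satisfies
\[
\bigl|\Pr[\mathcal D^{C^H,H}=1]-\Pr[\mathcal D^{E,\Sim^E}=1]\bigr|\le\varepsilon+2^{-\lambda}.
\]
Here $E$ is an ideal cipher with $k$-bit keys and $n$-bit blocks, and both $E$ and $C^H$ answer forward and inverse queries. The algorithms are uniform, and $\mathcal D$ may be computationally unbounded.
\end{theorem}

The theorem and its proof have several consequences.

\emph{First}, the two quantum models support the same cryptography. A scheme that is secure in a single-stage game with an ideal cipher stays secure when the cipher is replaced by $C^H$. A similar statement holds for composable protocols (Section~\ref{sec:cat}). Taking $k=0$ covers the model of an invertible random permutation.

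\emph{Second}, the block length is unrelated to the security level. The theorem holds for every $n$, and the distinguisher may query the whole domain.

\emph{Finally}, the proof isolates the part of the problem that is quantum. It passes through a \emph{listable} random function, which also returns all preimages of a given point. We build this from a random oracle with a routing network in which tokens move independently. Independence lets the simulator purify their routes as a product state, and search that state by Hamiltonian simulation. We then build the cipher from a listable function by shuffling with random transpositions. That step has a classical stateless simulator, which runs a strong stationary time backwards.

The simulator depends on $q$, and its size is polynomial in $1/\varepsilon$. This is \emph{$\varepsilon$-simulation}, familiar from post-quantum zero knowledge~\cite{CCY21}. It is weaker than the guarantee for the classical Feistel network, where one efficient simulator achieves negligible error. We get negligible error against polynomially many queries by allowing the simulator any superpolynomial size bound. We make no claim that the construction is practical.

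\subsection*{Related works}

Our security notion is a form of indifferentiability~\cite{MRH04}. Classically, the Feistel network with enough rounds is indifferentiable from an ideal cipher~\cite{CHK16}, and eight rounds suffice~\cite{DS16}. Those simulators record the queries and complete chains among them. Carstens et al.~\cite{CETU18} gave conjecture-based evidence against quantum analogues.

Zhandry's compressed oracles~\cite{Zha19} made stateful quantum simulation possible. Quantum indifferentiability has since been proved for constructions \emph{of random oracles}, including Merkle--Damg{\aa}rd~\cite{Zha19}, constructions from ideal ciphers~\cite{Zha21}, and the sponge~\cite{ACMT25}. Compressed oracles now exist for permutations and other groups~\cite{Car25,CM26,FLMNW26}, and the Feistel network is known to be a strong quantum pseudorandom permutation~\cite{Car25}. In that result the round functions are secret. Here they are public and must be simulated.

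We borrow the sparse representation of a purified function from~\cite{Zha19}; see~\cite{CMSZ19} for non-uniform distributions. Routing through a random intermediate node is due to Valiant~\cite{Val82}. The marking rule in Section~\ref{ssec:shuffle} is Broder's~\cite[Chapter~4B]{Dia88}, and the insertion bijection used with it is the Fisher--Yates one, which also underlies~\cite{MMW25}. Card shuffles have been used to build secret-key ciphers~\cite{HMR12}, and a secret-key counterpart of listable functions appears in~\cite{HPPY25}. The categorical language comes from~\cite{FKKKW26,BK23}.

\paragraph*{Structure of the paper} Section~\ref{sec:primer} recalls quantum oracles and three standard facts. Section~\ref{sec:cat} derives the translations from Theorem~\ref{thm:main}. Section~\ref{sec:concrete} proves that theorem; its two main steps are Theorems~\ref{thm:lf} and~\ref{thm:shuffle}. Section~\ref{sec:conc} lists open questions.

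\section{A Primer on Quantum Oracles}\label{sec:primer}

\subsection{Oracles}

Quantum access to a function $f$ means access to the unitary $\ket{x,y}\mapsto\ket{x,y\oplus f(x)}$. When an oracle consists of several functions, the choice among them is part of the input. A classical algorithm that computes a function using oracles gives quantum access to that function, by computing, copying the result and uncomputing.

The \emph{random oracle} $\RO_{m,\ell}$ is a uniformly random function $\bits^m\to\bits^\ell$. The \emph{ideal cipher} $\IC_{k,n}$ consists of an independent uniformly random permutation of $\bits^n$ for each key in $\bits^k$, together with the inverse permutations. We write $[m]=\{1,\dots,m\}$, and permutations compose from right to left.

\subsection{Three standard facts}

\begin{fact}[\cite{Zha12}]\label{fact:kwise}
A quantum algorithm making at most $Q$ queries has the same output distribution with a uniformly random function as with a $2Q$-wise independent one.
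\end{fact}

A simulator that knows a bound on its number of calls may therefore use a \emph{private random oracle} at polynomial cost.

\begin{fact}[\cite{BBBV97}]\label{fact:bbbv}
Let $O,O'$ be jointly distributed functions such that $\Pr[O'(z)\ne O(z)\mid O]\le\delta$ for every $z$ and every value of $O$. Then $q$ quantum queries distinguish $O$ from $O'$ with advantage at most $2q\sqrt\delta$.
\end{fact}

Indeed, let $\psi_i$ be the state before the $i$th query in the run with $O$, and let $\Pi$ project onto the inputs where the functions differ. The final states are within $2\sum_i\|\Pi\psi_i\|$ of each other, and $\mathbb E\|\Pi\psi_i\|^2\le\delta$.

A unitary $V$ \emph{block-encodes} an operator $K$ with normalization $\alpha$ if $(\bra0\otimes\id)V(\ket0\otimes\id)=K/\alpha$.

\begin{fact}[\cite{LC19,GSLW19}]\label{fact:ham}
If $V$ block-encodes a Hermitian $K$ with normalization $\alpha$, then $e^{iK}$ can be implemented to error $\eta$ with $\poly(\alpha,\log(1/\eta))$ controlled uses of $V$ and $V^\dagger$ and polynomially many further gates.
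\end{fact}

\section{The Translation, Categorically}\label{sec:cat}

\subsection{Resources and emulation}

We work in the symmetric monoidal category whose objects are lists of ports and whose morphisms are acyclic networks of stateful quantum machines, indexed by $\lambda$. A call hands a register to a machine, which may make calls of its own before returning it. A morphism is \emph{efficient} if its machines are uniform and answer their first $q$ calls with $\poly(\lambda,q)$ gates and calls. Efficient morphisms are closed under sequential and parallel composition.

As in~\cite{FKKKW26}, a \emph{resource} is a state $r\colon I\to X\otimes B_r$ with an honest interface $X$ and a backdoor $B_r$. An oracle becomes a resource by giving quantum access to the same sampled function at both. A \emph{protocol} is an efficient morphism $f\colon X\to Y\otimes B_f$. The next definition is the dummy-adversary form of security from~\cite{FKKKW26}, with the accuracy made explicit.

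\begin{definition}\label{def:emul}
A protocol $f$ is a \emph{statistical emulation} $r\to s$ if for every polynomial $p$ there is an efficient $b\colon B_s\to B_f\otimes B_r$ such that
\[
\begin{tikzpicture}[baseline=-2pt,font=\scriptsize]
\draw (0,.3)--(.8,.3); \draw (.8,.45)--(1.5,.45) node[right]{$Y$};
\draw (.8,.1)--(1.5,.1) node[right]{$B_f$};
\draw (0,-.35)--(1.5,-.35) node[right]{$B_r$};
\node[draw,fill=white,minimum height=11mm] at (0,0){$r$};
\node[draw,fill=white,minimum height=6mm] at (.8,.28){$f$};
\end{tikzpicture}
\;\approx_p\;
\begin{tikzpicture}[baseline=-2pt,font=\scriptsize]
\draw (0,.35)--(1.5,.35) node[right]{$Y$}; \draw (0,-.3)--(.8,-.3);
\draw (.8,-.1)--(1.5,-.1) node[right]{$B_f$};
\draw (.8,-.45)--(1.5,-.45) node[right]{$B_r$};
\node[draw,fill=white,minimum height=11mm] at (0,0){$s$};
\node[draw,fill=white,minimum height=6mm] at (.8,-.28){$b$};
\end{tikzpicture}
\]
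that is, $(f\otimes\id)\circ r\approx_p(\id\otimes b)\circ s$. Here $\approx_p$ means that, for all large $\lambda$, environments making at most $p(\lambda)$ calls have advantage at most $1/p(\lambda)$. A \emph{computational emulation} is defined in the same way, with environments restricted to circuits of size $p(\lambda)$.
\end{definition}

Statistical emulations are computational ones. Protocols with negligible simulation error satisfy the definition with $b$ independent of $p$.

\begin{lemma}[Composition]\label{lem:comp}
Emulations of either kind are closed under sequential composition. If $f\colon r\to s$ is a statistical emulation, then so is $f\otimes\id\colon r\otimes u\to s\otimes u$ for every resource $u$.
\end{lemma}

\begin{proof}
Let $f\colon r\to s$ and $g\colon s\to t$ be emulations, and fix $p$. Choose $p'\ge2p$ bounding a $p$-bounded environment with $g$ absorbed into it, and let $b$ be the simulator of $f$ for $p'$. Then choose $p''\ge2p$ bounding such an environment with $b$ absorbed into it, and let $b'$ be the simulator of $g$ for $p''$. Omitting identity wires,
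\[
g\circ f\circ r\;\approx\;g\circ b\circ s\;=\;b\circ g\circ s\;\approx\;b\circ b'\circ t .
\]
The equality is the interchange law, and each of the other steps costs at most $1/(2p)$. For the second claim, absorb $u$ into the environment, which makes no additional calls to $r$ or $s$.
\end{proof}

\subsection{Equivalence of the two models}

All lengths in this subsection are polynomials in $\lambda$.

\begin{theorem}[Translation]\label{thm:translation}
For all $k,n$ there are $m,\ell$ and a statistical emulation $\RO_{m,\ell}\to\IC_{k,n}$. For all $m,\ell$ there is a statistical emulation $\IC_{m,\ell}\to\RO_{m,\ell}$.

Consequently, for all resources $u$ and $t$, one can emulate $t$ from $u$ and an ideal cipher if and only if one can emulate it from $u$ and a random oracle. This holds both statistically and computationally.
\end{theorem}

\begin{proof}
The first emulation is Theorem~\ref{thm:main} with $q=p$ and $\varepsilon=1/(2p)$.

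The second is elementary. The protocol answers $x$ with $E_x(0)$. Given $H$, the simulator takes an independent ideal cipher $R$ and presents
\[
E_x(z)=R_x(z)\oplus R_x(0)\oplus H(x)
\]
and its inverse. This is a uniformly random cipher with $E_x(0)=H(x)$. The simulator obtains $R$ by running $C$ on a private random oracle. By Section~\ref{ssec:proof}, the whole table of the result is $2^{-\lambda}$-close to uniform.

The last claim follows from Lemma~\ref{lem:comp}, by precomposing with these emulations.
\end{proof}

Both protocols are deterministic and stateless, so each party can run its own copy.

For game-based security the dependence on $\varepsilon$ disappears. A \emph{single-stage} game is one with a single adversary that keeps its state throughout; some such restriction is needed even classically~\cite{RSS11}.

\begin{corollary}[Games]\label{cor:games}
Consider a single-stage game in which the challenger makes polynomially many oracle calls. Suppose that with an ideal cipher every quantum polynomial-time adversary wins with probability at most $\gamma(\lambda)$ plus a negligible function. Then the same holds when the challenger uses $C^H$ and the adversary has quantum access to $H$. The analogous statement holds from random oracles to ideal ciphers.
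\end{corollary}

\begin{proof}
Suppose $\mathcal A$ wins with probability at least $\gamma+2/p$ for infinitely many $\lambda$. Enlarge the polynomial $p$ so that it bounds the calls of $\mathcal A$ and the challenger together, and let $b$ be the simulator for $p$. Then $\mathcal A$ composed with $b$ is a polynomial-time adversary in the original game. It wins with probability at least $\gamma+1/p$ infinitely often, a contradiction.
\end{proof}

\section{The Translation, Concretely}\label{sec:concrete}

\subsection{Parameters and listable functions}

Let $N=2^n$ and $\kappa=C_0(\lambda+k+n)$, where $C_0$ is a large absolute constant. Put
\[
\Delta=4(n+1)\kappa,\qquad c_\ell=(\ell+1)\Delta,\qquad d=2c_{2n}.
\]
Call a quantity \emph{tiny} if it is at most $2^{k+2n-\kappa}$ times a fixed polynomial in $\kappa$. For $C_0$ large enough, the tiny quantities below add up to at most $2^{-\lambda}$.

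Every object is sampled independently for each key, and the key is part of every query. We suppress it in the notation. The factor $2^k$ in the definition of tiny pays for a union bound over keys.

We sometimes read an element of a finite set of size $M$, such as a symmetric group, from an oracle value. We do so by reducing an integer of at least $\kappa+\log_2M$ bits modulo $M$ and unranking. The remainder and the quotient are $2^{-\kappa}$-close to independent and uniform. We use $O(2^knN)$ such values, so treating them as exactly uniform costs a tiny error.

\begin{definition}
Let $\mathcal X=\bits^n\times[2\Delta]$. The \emph{listable function} $\LF$ consists of a uniformly random $F\colon\mathcal X\to\bits^n$ and the function $\lst$, where $\lst(y)$ is the sorted list of the elements of $F^{-1}(y)$, cut off after $d$ entries.
\end{definition}

A fibre of $F$ has mean size $2\Delta$, and $d\ge6\Delta$. So it has more than $d$ elements with probability at most $(e/3)^{6\Delta}\le2^{-\kappa}$.

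\subsection{Searching a lazily sampled function}

A compressed oracle answers a query about one value of a random function $w$. We need to answer a query about exponentially many values: which points of a huge set does $w$ map into a sparse set? This can be done when the expected number of such points is small.

\begin{lemma}[Lazy search]\label{lem:search}
Let $Z$ be a finite set of strings, let $w\colon Z\to\bits^n$ be uniformly random, and let $\mu\ge1$. Suppose that each query $e$ specifies
\begin{itemize}
\item a set $I_e=\bits^{i_e}$ and a partial injection $\varphi_e$ from $I_e$ to $Z$, with image $A_e$;
\item a subcube $B_e\subset\bits^n$ fixing $m_e\ge1$ coordinates, with $|I_e|\,2^{-m_e}\le\mu$.
\end{itemize}
Suppose that $i_e$, the description of $B_e$, and the partial maps $\varphi_e,\varphi_e^{-1}$ are computed by a classical circuit of size $s$, possibly with gates for a fixed oracle. Let $\Search_w(e)$ be the sorted list of $\{z\in A_e:w(z)\in B_e\}$, cut off after $c$ entries.

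For all $Q$ and $\eta$ there is a stateful quantum circuit of size $\poly(s,n,c,\mu,Q,\log(1/\eta))$, with gates for the same oracle, that simulates $\Search_w$. That is, an algorithm making $Q$ queries, with no other access to $w$, distinguishes the two with advantage at most $\eta$.
\end{lemma}

\begin{proof}
Purify $w$. There is one $n$-qubit \emph{site} for each $z\in Z$, initially in the uniform superposition $\ket+$. A query $e$ applies the unitary $O_e\ket y\ket w=\ket{y\oplus\Search_w(e)}\ket w$. This is a perfect simulation.

In the Hadamard basis, call a site \emph{excited} if its label is nonzero, the zero label being $\ket+$. Let $\Pi_t$ project onto the basis states with at most $t$ excited sites. Such a state is stored as the sorted list of its excited sites and their labels. All operations below are controlled on $e$, and all bounds are uniform in $e$.

\emph{A change of frame.} Let $\sin\vartheta=2^{-m_e/2}$, so that $\vartheta^2|I_e|\le\pi^2\mu/4$. Let $\ket B$ and $\ket{\bar B}$ be the uniform superpositions over $B_e$ and its complement. Then
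\[
\ket+=\sin\vartheta\ket B+\cos\vartheta\ket{\bar B},\qquad
\ket-:=\cos\vartheta\ket B-\sin\vartheta\ket{\bar B}
\]
are orthonormal. The rotation $R=\exp(\vartheta(\ket-\bra+-\ket+\bra-))$ sends $\ket{\bar B}$ to $\ket+$.

In the Hadamard basis, $\ket-$ is a signed uniform superposition of the nonzero labels supported on the $m_e$ fixed coordinates. Hence $\ket-$ can be prepared, and $R$ applied, to exponential precision in polynomial time.

Applying $R$ at every site of $A_e$ gives the unitary $\exp(G)$, where
\[
G=\vartheta(a-a^\dagger),\qquad a=\sum_{z\in A_e}(\ket-\bra+)_z .
\]
Write $O_e=\exp(-G)\,O'_e\exp(G)$. We implement the three factors separately.

\emph{The middle factor.} Let $\Pi_B$ project one site onto the values in $B_e$. The unitary $O_e$ coherently measures $\Pi_B$ at all sites of $A_e$ and adds the list of successes to $y$. So $O'_e$ does the same with $R\Pi_BR^\dagger$.

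This projector annihilates $\ket+$, because $\Pi_B\ket{\bar B}=0$. Thus unexcited sites never succeed, and excited sites stay excited. We can therefore implement $O'_e$ by scanning the stored list, and it commutes with every $\Pi_t$.

\emph{A block-encoding of $G$.} Consider the following operation on lists of length at most $h$.
\begin{enumerate}
\item Prepare a uniform superposition over $I_e$, and use $\varphi_e$ and $\varphi_e^{-1}$ to replace the index by the site $z$.
\item Raise a failure flag if $z$ is undefined, if $z$ is already listed, or if the list is full.
\item Insert $z$ with a label in state $\ket-$. Keep only the position $j\in[h]$ of the new entry in the ancilla. This is reversible, as the new list and $j$ determine the old list and the entry.
\item Project $j$ onto the uniform superposition over $[h]$, and project onto the flag being down.
\end{enumerate}
This block-encodes $\Pi_ha\Pi_h$ with normalization $\sqrt{|I_e|h}$. A linear combination with its adjoint block-encodes $G_h:=\Pi_hG\Pi_h$ with normalization
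\[
2\vartheta\sqrt{|I_e|h}\le\pi\sqrt{\mu h}.
\]
A controlled rotation makes the normalization equal to $\pi\sqrt{\mu h}$ for all $e$. In particular $\|G_h\|\le\pi\sqrt{\mu h}$ for every $h$. Since $iG_h$ is Hermitian, Fact~\ref{fact:ham} implements $\exp(\pm G_h)$ efficiently.

\emph{Truncation.} Take an integer $J\ge900\mu Q+\log_2(16Q/\eta)$ and put $h=2QJ$. Let $t\le h-J$. The operator $G$ changes the number of excited sites by one. Hence $G^j\Pi_t=G_h^j\Pi_t$ for $j\le J$. For $j>J$, the norm bound shows that $\|G^j\Pi_t\|/j!$ and $\|G_h^j\Pi_t\|/j!$ are both at most
\[
\Bigl(\frac{e\pi\sqrt{\mu(h+j)}}{j}\Bigr)^{j}
\le\Bigl(e\pi\sqrt{3\mu Q/J}\Bigr)^{j}\le2^{-j},
\]
where $e$ here is Euler's number. So on the range of $\Pi_t$, both $\exp(\pm G)$ and $\exp(\pm G_h)$ are within $2^{-J}$ of the same Taylor polynomial of degree $J$. That polynomial maps into the range of $\Pi_{t+J}$.

A run contains $2Q$ exponentials. Replace them one at a time by their Taylor polynomials. After $i$ replacements the vector at that point lies in the range of $\Pi_{iJ}$ and has norm at most $(1+2^{-J})^i\le2$. The exact run and the run using $G_h$ therefore both end within $4Q2^{-J}$ of the same vector, and within $\eta/2$ of each other. Implementing each of the $3Q$ factors to error $\eta/(6Q)$ completes the proof.
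\end{proof}

\subsection{Listable functions from random oracles}

We route the elements of $\mathcal X$, called \emph{tokens}, through a network. Its capacity grows slightly from level to level. The slack allows tokens to move independently, while each slot still has at most one predecessor.

The network has levels $0,\dots,2n$, each with node set $\bits^n$. For $\ell<2n$ and $\beta\in\bits$, the node $v=v_1\cdots v_n$ of level $\ell$ has an edge $v\beta$ to the node $v_2\cdots v_n\beta$ of level $\ell+1$. This edge is said to have level $\ell+1$, and it carries $c_{\ell+1}$ \emph{slots}.

A node of level $\ell\ge1$ thus has $2c_\ell$ incoming slots, which we order once and for all. The node $a$ of level $0$ has $2c_0=2\Delta$ incoming slots, holding the tokens $(a,i)$.

At each node $v$ of level $\ell<2n$, the oracle $H$ specifies a \emph{table}
\[
(b,\alpha_0,\alpha_1)\in\bits^{2c_\ell}\times\Sym(c_{\ell+1})^2 .
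\]
It assigns a bit to each incoming slot. The $j$th slot with bit $\beta$ is connected to slot $\alpha_\beta(j)$ of the edge $v\beta$. The table \emph{overflows} if some bit occurs more than $c_{\ell+1}$ times. By Hoeffding's inequality this has probability at most $2\exp(-\Delta^2/c_\ell)\le2^{-\kappa}$. So the probability that any table overflows is tiny.

The construction $C_1^H$ computes $F(x)$ by following the token $x$ to level $2n$ and returning its node. It computes $\lst(y)$ by following each of the $d$ incoming slots of $y$ backwards and sorting the tokens it reaches. If it meets an overflow, it returns zeros. It runs in time $\poly(\kappa)$.

\begin{theorem}\label{thm:lf}
The whole table of $C_1^H$ is within tiny statistical distance of $\LF$. For every $q$ there is a quantum simulator $\Sim_1$ of size $\poly(\kappa,q)$ such that $q$ queries distinguish $(C_1^H,H)$ from $(\LF,\Sim_1^{\LF})$ with tiny advantage.
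\end{theorem}

\begin{proof}
We first generate the tables in another order, starting from $F$. We then show that each table can be computed locally.

\emph{Tables from routes.} Let $w\colon\mathcal X\to\bits^n$ be uniformly random and independent of $F$. The \emph{route} of the token $x=(a,i)$ is the $3n$-bit string $a\,w(x)\,F(x)$. Its edge of level $\ell$ consists of bits $\ell,\dots,\ell+n$ of this string. Let $\Tok(e)$ be the set of tokens whose route uses the edge $e$.

Choose a uniform $r_e\in\Sym(c_\ell)$ for each edge $e$ of level $\ell$. Place the $j$th token of $\Tok(e)$ in slot $r_e(j)$. Also choose a uniform table $(b',\gamma_0,\gamma_1)$ for each node. Going up the levels, define the table of the node $v$ as follows, and stop if it overflows.
\begin{itemize}
\item At an occupied incoming slot, $b$ is the next bit of the token's route. At an empty slot, $b$ agrees with $b'$.
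\item If the $j$th slot with bit $\beta$ is occupied, then $\alpha_\beta(j)$ is the slot of that token on the edge $v\beta$. The other indices, in increasing order, receive the unused slots in the order in which $\gamma_\beta$ lists them.
\end{itemize}
If $b$ does not overflow, then $|\Tok(v\beta)|\le c_{\ell+1}$, so the second rule makes sense.

Condition on all the randomness used for the tables below level $\ell$. The strings $b$ at level $\ell$ consist of fresh route bits and fresh bits of $b'$, so they are independent and uniform. Given these strings, and no overflow, each $\alpha_\beta$ is a uniform injection on the occupied indices, extended uniformly to a permutation. These permutations are therefore independent and uniform as well.

By induction, this process can be coupled with the real one so that they agree unless a table overflows. Without overflow, the tables carry each token $x$ along its route to $F(x)$, and no fibre has more than $d$ elements. So $C_1$ computes exactly $F$ and $\lst$. This proves the first claim. It also shows that the two worlds are within tiny distance if $H$ is answered from these tables.

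\emph{Local computation.} The table of $v$ is determined by $\Tok(e)$ and $r_e$ for the at most four edges at $v$, together with $(b',\gamma_0,\gamma_1)$. The simulator reads everything except $\Tok(e)$ from a private random oracle. That oracle also supplies the quotients needed to encode tables as values of $H$, and the values of $H$ at unused addresses. On inconsistent data the simulator returns zeros.

Each set $\Tok(e)$ is a search query to $w$:
\begin{itemize}
\item Let $e$ have level $\ell\le n$. It fixes the last $n-\ell+1$ bits of $a$ and the first $\ell$ bits of $w(x)$. The candidates are indexed by $\bits^{\ell-1}\times[2\Delta]$, and $m_e=\ell$.
\item Let $e$ have level $n+j$ with $j\ge1$. It fixes the last $n-j+1$ bits of $w(x)$ and the first $j$ bits of $F(x)$. The candidates are the entries of $\lst(y)$ for the $y$ with that prefix. They are indexed by $\bits^{n-j}\times[d]$, and $m_e=n-j+1$. The index of a candidate $x$ is recovered from $F(x)$ and $\lst(F(x))$.
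\end{itemize}
After padding the index sets to powers of two, $|I_e|2^{-m_e}\le d$ in both cases. Without overflow, $\Search_w(e)$ with cutoff $d$ equals $\Tok(e)$.

Thus a classical algorithm computes each value of $H$ from $\LF$, the private oracle and four calls to $\Search_w$. The simulator runs it coherently. It replaces $\Search_w$ by the circuit of Lemma~\ref{lem:search}, with $\mu=d$, $Q=8q$ and $\eta=2^{-\kappa}$. The lemma applies for each fixed $F$, since $w$ is independent of $F$ and is accessed in no other way.
\end{proof}

\subsection{Ideal ciphers from listable functions}\label{ssec:shuffle}

Put $T=\Delta N$ and identify $\mathcal X$ with $[T]\times\bits$. Read $F$ as a sequence of $T$ \emph{steps}:
\[
u_t=F(t,0),\qquad v_t=F(t,1),\qquad \tau_t=(u_t\;v_t).
\]
The transposition $\tau_t$ is the identity if $u_t=v_t$. Let $P_t=\tau_t\cdots\tau_1$. Our cipher is $P=P_T$. We think of $P_t(c)$ as the position of the \emph{card} $c$ at time $t$.

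A \emph{chain} is an increasing sequence of steps in which consecutive steps share a position. Let $D=22\Delta$. The expected number of chains of $D$ steps is at most
\[
\binom TD\Bigl(\frac4N\Bigr)^{D-1}\le N\Bigl(\frac{4e\Delta}{D}\Bigr)^{D}\le N2^{-D}.
\]
Call $F$ \emph{regular} if it has no such chain and all its fibres have at most $d$ elements. Then $F$ is regular except with tiny probability.

The construction $C_2^{\LF}$ computes $P(x)$ by following the card $x$. It uses $\lst$ to find the next step involving the current position, and moves accordingly. It computes $P^{-1}$ by going backwards in time. The steps it visits form a chain, so it may stop after $D$ of them. It runs in time $\poly(\kappa)$ and is correct for regular $F$.

\begin{theorem}\label{thm:shuffle}
For all $q$ and $\varepsilon$ there is a simulator $\Sim_2$ of size $\poly(\kappa,q,1/\varepsilon)$ such that $q$ queries distinguish $(C_2^{\LF},\LF)$ from $(E,\Sim_2^E)$ with advantage at most $\varepsilon$ plus a tiny amount.
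\end{theorem}

The simulator has to find a shuffle whose outcome is a given permutation $\pi$. We allow it to be wrong on a sparse secret set of cards. Let $S\subseteq\bits^n$ contain each point independently with probability $\delta$, independently of $F$.

Define sets of \emph{marked} positions, starting from $M_0=S$. Step $t$ is \emph{special} if
\[
u_t\notin M_{t-1}\quad\text{and}\quad v_t\in M_{t-1}\cup\{u_t\}.
\]
For a special step put $M_t=M_{t-1}\cup\{u_t\}$. For any other step put $M_t=\tau_t(M_{t-1})$.

The \emph{skeleton} $\Sigma$ of $(F,S)$ consists of $S$, the set of special steps, all the $u_t$, and the $v_t$ of the non-special steps. It determines every $M_t$. It is \emph{complete} if $M_T=\bits^n$.

Let $g_t$ be the product $\tau_t\cdots\tau_1$ with the special steps omitted, and let $A_t=g_t^{-1}(M_t)$. Both depend only on $\Sigma$. We have $A_0=S$. At a non-special step, $A_t=A_{t-1}$. At a special step, $A_t$ gains the single point $x_t=g_t^{-1}(u_t)$, which we say is \emph{born} at time $t$.

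\begin{lemma}[Filling a skeleton]\label{lem:fill}
For every $S$, the skeleton is complete except with probability $2^{-\kappa}$. Let $\rho$ be a uniformly random permutation of $S$, fixing all other points, and let $\pi=P\rho$. Conditioned on any complete skeleton $\Sigma$, the permutation $\pi$ is uniform, and $F$ is a function $\Fill(\Sigma,\pi)$ of $\Sigma$ and $\pi$.

Explicitly, let $\theta=g_T^{-1}\pi$. At each special step,
\begin{equation}\label{eq:fill}
v_t=g_t(y_t),
\end{equation}
where $y_t$ is the first of $\theta(x_t),\theta^2(x_t),\dots$ that lies in $A_t$.
\end{lemma}

\begin{proof}
When $m$ positions are marked, the next step is special with probability $(N-m)(m+1)/N^2$. From any state, the expected time to mark everything is therefore at most
\[
\sum_{m=0}^{N-1}\frac{N^2}{(N-m)(m+1)}\le2N(n+1).
\]
By Markov's inequality, each block of $4N(n+1)$ steps finishes the marking with probability at least $1/2$. There are $\kappa$ such blocks.

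Now fix a complete $\Sigma$. The functions $F$ with this skeleton are exactly those obtained by choosing any $v_t\in M_t$ at each special step. So the points $y_t:=g_t^{-1}(v_t)$ are independent, with $y_t$ uniform in $A_t$.

Put $\theta_t=g_t^{-1}P_t\rho$, so that $\theta_0=\rho$ and $\theta_T=\theta$. At a non-special step, $\theta_t=\theta_{t-1}$. At a special step, $g_t=g_{t-1}$ and
\[
\theta_t=g_t^{-1}\tau_tg_t\,\theta_{t-1}=(x_t\;y_t)\,\theta_{t-1}.
\]
By induction $\theta_t$ permutes $A_t$ and fixes every other point. It arises from $\theta_{t-1}$ by inserting $x_t$ just before $y_t$ in its cycle, or as a fixed point if $y_t=x_t$. This insertion is a bijection
\[
\Sym(A_{t-1})\times A_t\to\Sym(A_t),
\]
whose inverse reads off $y_t=\theta_t(x_t)$ and deletes $x_t$ from its cycle.

Hence $\theta$ is uniform, and so is $\pi=g_T\theta$. Moreover, $\theta_t$ is obtained from $\theta$ by deleting the points outside $A_t$ from their cycles. This gives the stated description of $y_t$.
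\end{proof}

\begin{lemma}[Locality]\label{lem:local}
Let $\delta>0$. Let $F^0$, $S$ and $\pi$ be independent, with $F^0$ and $\pi$ uniform, and let $\Sigma$ be the skeleton of $(F^0,S)$. There is a deterministic algorithm, running in time $\poly(\kappa,1/\delta)$ with access to $F^0$, its lists, membership in $S$ and $\pi^{\pm1}$, with the following property. Except with tiny probability, it computes every value and every list of $\Fill(\Sigma,\pi)$ correctly.
\end{lemma}

\begin{proof}
Let $L=\lceil\kappa/\delta\rceil$. A set of $L$ points chosen independently of $S$ avoids $S$ with probability at most $2^{-\kappa}$. Assume that $F^0$ is regular and $\Sigma$ is complete, which fails with tiny probability. Cards and steps refer to $F^0$. Every loop below is cut off at its stated bound, so the running time holds in all cases.

\emph{Testing marks.} Call a card marked at time $t$ if its position is in $M_t$. At step $t$, call the card at $u_t$ the \emph{first} card and the card at $v_t$ the \emph{second}. The rule for $M_t$ says that cards keep their marks, and that the first card becomes marked if the second is marked or the two coincide.

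Draw an arrow $(c,t)\to(c',t'-1)$ whenever $t'\le t$, and $c$ and $c'$ are the first and second cards of step $t'$. Then $c$ is marked at time $t$ exactly when some path from $(c,t)$, possibly empty, reaches a card of $S$ or uses an arrow between equal cards.

Search these paths in a fixed order, and stop once $L$ distinct cards have been seen. Answer yes if the search was stopped, saw a card of $S$, or used an arrow between equal cards. Otherwise answer no. Each card takes part in fewer than $D$ steps. So the search visits $O(LD)$ pairs, and it finds their arrows by following cards forwards and backwards.

The answer is wrong only if the $L$ cards seen all avoid $S$. These cards depend only on $F^0$ and the starting pair. A union bound over the $N(T+1)$ starting pairs shows that all answers are right except with tiny probability. We can now test membership in any $M_t$, and hence whether a step is special.

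\emph{Following the skeleton.} To compute $g_t^{\pm1}(p)$, follow $p$ through the steps that involve its current position, without moving at the special ones. The steps examined form a chain, so there are fewer than $D$. The same walk finds the birth time of a point $x\notin S$, namely the special step $t$ with $u_t=g_t(x)$. We can therefore test membership in $A_t$ and evaluate $\theta^{\pm1}$.

\emph{Values.} Since $\pi$ is uniform and independent of $(F^0,S)$, so is $\theta=g_T^{-1}\pi$. Except with tiny probability, then, every run of $L$ distinct consecutive points on a cycle of $\theta$ meets $S$.

In that case $y_t=\theta^j(x_t)$ for some $1\le j\le L$. Indeed, within $L$ iterations we either return to $x_t$ or meet $S$, and both lie in $A_t$. So we can evaluate~\eqref{eq:fill}. All other values of $\Fill(\Sigma,\pi)$ are those of $F^0$.

\emph{Lists.} Fix a position $p$. Its preimages of the form $(t,0)$, and those of the form $(t,1)$ with $t$ non-special, are read from the list of $p$ under $F^0$. It remains to find the special steps with $g_t(y_t)=p$, that is, with $y_t=g_t^{-1}(p)$.

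As $t$ varies, $g_t^{-1}(p)$ changes only at steps of $F^0$ that involve $p$. So it takes at most $d+1$ values $y$, all of which we can compute. If $y_t=y$, then $x_t$ is one of $\theta^{-1}(y),\dots,\theta^{-L}(y)$. For each of these at most $(d+1)L$ candidates outside $S$, compute its birth time $t$ and then $v_t$ by~\eqref{eq:fill}. Keep $(t,1)$ if $v_t=p$. Finally, remove repetitions, sort, and cut off after $d$ entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shuffle}]
Let $\delta$ be the largest power of $1/2$ not exceeding $(\varepsilon/2q)^2$. We pass through four worlds. In each, a permutation comes with its inverse and a function comes with its lists.
\begin{enumerate}
\item The world $(P,F)$ is within tiny distance of the real one, since $F$ is regular except with tiny probability.

\item The world $(P\rho,F)$ differs from the first only at forward queries in $S$ and inverse queries in $P(S)$. The set $S$ is independent of $F$, so given $F$ each query point is affected with probability at most $\delta$. By Fact~\ref{fact:bbbv}, the advantage between the two worlds is at most $2q\sqrt\delta\le\varepsilon$.

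\item The next world is $(\pi,\Fill(\Sigma,\pi))$, where $\Sigma$ is the skeleton of a fresh pair $(F^0,S)$ and $\pi$ is independent and uniform. If $\Sigma$ is incomplete, define $\Fill$ arbitrarily. By Lemma~\ref{lem:fill}, this world is within tiny distance of the second.

\item Finally, compute $\Fill$ by the algorithm of Lemma~\ref{lem:local}. Read $S$ from a private random oracle, and obtain $F^0$ and its lists by running $C_1$ on another. By that lemma and the first claim of Theorem~\ref{thm:lf}, the change is tiny.
\end{enumerate}
In the last world, the permutations $\pi$ for the various keys form an ideal cipher $E$. The second interface is a classical algorithm with access to $E$ and to private random oracles. Let $\Sim_2$ run it coherently, using Fact~\ref{fact:kwise} for the private oracles.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}

Let $C$ be $C_2$ run on top of $C_1$. A $q$-query distinguisher with $C_2$ absorbed into it makes $\poly(\kappa,q)$ queries. Choose $\Sim_1$ for that bound. By Theorem~\ref{thm:lf}, we can replace $(C^H,H)$ by $(C_2^{\LF},\Sim_1^{\LF})$ at tiny cost.

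The distinguisher with $\Sim_1$ absorbed into it again makes $\poly(\kappa,q)$ queries. Choose $\Sim_2$ for that bound and for $\varepsilon$. By Theorem~\ref{thm:shuffle}, we can pass to $(E,\Sim^E)$, where $\Sim$ runs $\Sim_1$ on top of $\Sim_2$. The total error is at most $\varepsilon+2^{-\lambda}$, and $\Sim$ has size $\poly(\kappa,q,1/\varepsilon)$. \qed

\smallskip
Lemma~\ref{lem:fill} with $S=\emptyset$ also shows that $P$ is within tiny distance of uniform. So the whole table of $C^H$ is $2^{-\lambda}$-close to an ideal cipher, as used in Theorem~\ref{thm:translation}.

\section{Conclusions and Outlook}\label{sec:conc}

We have built ideal ciphers from random oracles against superposition queries. Together with composition, this gives translations between the two quantum models in both directions. Several questions remain.

\begin{itemize}
\item Is there a polynomial-time simulator with negligible error? Theorem~\ref{thm:lf} already has exponentially small error. The whole loss comes from the set $S$: errors occur with density $\delta$, and finding $S$ along a cycle takes about $1/\delta$ steps.

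\item Is the Feistel network itself quantum indifferentiable? Our argument relies on tokens moving independently, which they do not in a Feistel network.

\item Lemma~\ref{lem:search} simulates queries that depend on exponentially many values of a random function. Which other idealized resources can be related by choosing hidden variables that it can search? Each such emulation would add another translation of the kind sought in~\cite{FKKKW26}.
\end{itemize}

\paragraph*{AI disclosure} This manuscript was written by a language model. Its proofs have not been machine-checked.

\end{document}
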